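\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainagain}{Theorem \ref{thm:main} (restated)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\mainbody}{For all constants $\eps>0$, $k$, $d$ and $q$, the stoquastic
$(k,d,q)$-Local Hamiltonian problem with arbitrary thresholds satisfying
$\beta-\alpha\ge\eps$ is in \textup{NP}.}

\title{Stoquastic Hamiltonians with a Constant Promise Gap are in NP}
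\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aharonov and Grilo showed that an NP verifier can tell a frustration-free
stoquastic Hamiltonian of bounded degree from a constantly frustrated one,
provided that its terms are uniform. They asked whether uniformity is needed, and
whether the yes-instances may have arbitrary groundenergy. We settle both
questions: the bounded-degree stoquastic Local Hamiltonian problem with a constant
promise gap is in NP, with no further condition on the terms or on the thresholds.
To our knowledge this problem was not previously known to be in MA. It follows
that a PCP theorem for StoqMA is equivalent to StoqMA $=$ NP. The witness
describes a random walk whose transition rates are low-degree polynomials in its
own past coin tosses. Its existence rests on a structural result: every such
Hamiltonian has a low-energy state whose amplitude ratios are stable under small
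changes of the string.

As a side result, we show that the frustration-free problem stays in NP for a
promise gap of order $1/\log\log n$. This removes the uniformity assumption from a
recent theorem of Chattopadhyay, Renard and Spooner.
\end{abstract}

\section{Introduction}

Does randomness help in verifying proofs? Plausible circuit lower bounds imply
that the chain
\[
  \mathrm{NP}\subseteq\mathrm{MA}\subseteq\mathrm{StoqMA}\subseteq\mathrm{AM}
\]
collapses to NP~\cite{KvM02}, but none of these inclusions is known to be an
equality. Aharonov and Grilo~\cite{AG19} tied the first one to quantum PCPs: gap
amplification for a certain family of Hamiltonians is possible exactly when
MA $=$ NP. Their family is a special case of the stoquastic Hamiltonians, and
their argument depends on its special features. Here we prove the corresponding
statement for all stoquastic Hamiltonians of bounded degree, which extends the
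connection from MA to StoqMA. We first recall how these classes arise from
Hamiltonians.

\subsection{Stoquastic Hamiltonians and their complexity}

In the Local Hamiltonian problem one receives $H=\frac1m\sum_a H_a$, where each
term acts on a few of $n$ qudits, and two thresholds $\alpha<\beta$. The task is
to decide whether the smallest eigenvalue of $H$, its \emph{groundenergy}, is at
most $\alpha$ or at least $\beta$. The difference $\beta-\alpha$ is the
\emph{promise gap}. The Hamiltonian is \emph{stoquastic} if the off-diagonal
entries of its terms are real and non-positive~\cite{BDOT08}.

With an inverse polynomial gap, the stoquastic problem is complete for
StoqMA~\cite{BBT06}, and this holds already for the transverse-field Ising model
on graphs of degree three~\cite{BH17}. If the terms are positive semi-definite and
$\alpha=0$, so that yes-instances are \emph{frustration-free}, the problem is
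MA-complete~\cite{BBT06,BT09}. It remains so for \emph{uniform} terms, whose
groundspaces are spanned by uniform superpositions over disjoint sets of
strings~\cite{AG19}.

\subsection{Stoquastic PCPs}

By the PCP theorem~\cite{ALMSS98,Din07}, constraint satisfaction stays NP-hard
when the promise gap is a constant. The quantum PCP conjecture asserts the
analogous statement for local Hamiltonians and QMA~\cite{AAV13}. It is natural to
ask what happens in between.

The main theorem of~\cite{AG19} places the constant-gap problem in NP for uniform
stoquastic Hamiltonians of bounded degree with $\alpha=0$. A second theorem there
allows negligible $\alpha$. Chattopadhyay, Renard and Spooner~\cite{CRS26} lowered
the gap to order $1/\log\log n$, again for uniform terms and $\alpha=0$.

These results do not apply when the groundenergy is a positive constant, which is
the typical situation in physics. Two questions were therefore left open
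in~\cite{AG19}: the non-uniform case, and the case of arbitrary $\alpha$. The
first is raised again in~\cite{CRS26}, and the second in~\cite{AGL25}.

\subsection{Our Contribution}

We answer both questions.

\paragraph{Definition (Informal).} An instance of the \emph{stoquastic
$(k,d,q)$-Local Hamiltonian problem} consists of thresholds $\alpha<\beta$ and
stoquastic terms $0\le H_a\le I$ on qudits of dimension $q$. A term touches at
most $k$ qudits, and a qudit is touched by at most $d$ terms.\\
\textbf{Yes.} The groundenergy of $H=\frac1m\sum_aH_a$ is at most $\alpha$.\\
\textbf{No.} It is at least $\beta$.

\begin{theorem}[\textbf{Main: the gapped stoquastic problem is in NP}]
\label{thm:main}
\mainbody
\end{theorem}

The best upper bound that we know of for this problem was StoqMA. The theorem
covers, for example, the energy per spin of a transverse-field Ising model with
bounded couplings of either sign on any bounded-degree graph.

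Diagonal Hamiltonians are stoquastic. So the bounded-occurrence form of the PCP
theorem makes the problem NP-hard for suitable constants, and it is then
NP-complete by Theorem~\ref{thm:main}. This gives the following.

\begin{corollary}[Stoquastic PCPs and collapses]\label{cor:pcp}
Let $\mathcal C$ be any of \textup{MA}, \textup{StoqMA} and \textup{QMA}. The
problem of Theorem~\ref{thm:main} is $\mathcal C$-hard for some choice of the
constants if and only if $\mathcal C=\textup{NP}$.
\end{corollary}

In particular, to derandomize MA it suffices to find a gap amplification that
outputs stoquastic Hamiltonians of bounded degree. It need not preserve uniformity
or frustration-freeness. That this would follow from containment in NP was pointed
out in~\cite{AGL25}.

Theorem~\ref{thm:main} needs a constant gap. For frustration-free instances, a
separate and much shorter argument reaches the gap of~\cite{CRS26} without their
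uniformity assumption.

\begin{theorem}[\textbf{Sub-constant gap without uniformity}]\label{thm:ff}
For all $k,d,q$ there is a constant $C$ such that the stoquastic $(k,d,q)$-Local
Hamiltonian problem with $\alpha=0$ and $\beta\ge C/\log\log n$ is in \textup{NP}.
\end{theorem}

\subsection{Proof overview and main ideas}

The verifiers of~\cite{AG19,CRS26} explore the random walk of Bravyi and
Terhal~\cite{BT09}. This walk is governed by the ratios $\psi(y)/\psi(x)$ of
groundstate amplitudes at neighboring strings. Without frustration, these ratios
can be read off the terms. With frustration, they are unknown functions of the
whole string, and we know no short description of them. We therefore let the
prover supply a walk. The proof has three parts.

The first part shows that \emph{every} walk gives an upper bound on the
groundenergy. Write the Hamiltonian as a diagonal potential $V$ minus a sum of
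local flips with amplitudes $J_i$. A walk may perform flip $i$ at any rate $r_i$,
depending arbitrarily on the past. Per unit of time, we charge it
$V+\sum_i\big(r_i\log(r_i/J_i)-r_i\big)$. Its average charge over time $\Theta$ is
at least the groundenergy minus $n/\Theta$, so a constant amount of time is enough
for a constant promise gap.

\begin{example}
For one qubit with Hamiltonian $-\ket0\bra1-\ket1\bra0$, flipping at rate $r$
costs $r\log r-r$. The minimum over $r$ is $-1$, which is the groundenergy.
\end{example}

The second part, which is the main step, replaces the groundstate by a
\emph{smooth} state of nearly the same energy. Smooth means that changing a small
fraction of the bits, even adversarially, barely changes most of the amplitude
ratios. We first pass the groundstate distribution through a little noise. The
log-probability of a string $x$ is then the optimum of a concave program, whose
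solution is the posterior distribution of the noiseless string. This solution may
jump abruptly as $x$ varies. We subtract from the objective a small multiple of
the energy at $x$, written as a strongly convex function of the local marginals of
the posterior. This has two effects. Strong convexity removes the jumps. And since
the penalty is the energy itself, it shifts weight towards strings of lower
energy, so the energy of the state does not deteriorate.

The third part compresses the walk of the smooth state. We run it for a constant
number of parallel rounds. By smoothness its rates are noise-stable functions of
the coins tossed so far, and so they are close to polynomials of constant degree.
These polynomials and a starting string form the witness. Each local charge is
then determined by constantly many polynomial threshold functions. For those, an
unconditional pseudorandom generator of logarithmic seed length is
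known~\cite{MZ13}, and so the verifier needs no randomness.

\subsection{Related work, implications and open problems}

\paragraph{Origins of the ingredients.}
The charge above is the stochastic-control form of the Donsker--Varadhan formula
for a principal eigenvalue~\cite{DV75}. The smoothing step is inspired by
Lasry--Lions regularization~\cite{LL86}, and penalizing a posterior is familiar in
machine learning~\cite{GGGT10}. The passage from noise stability to low degree is
standard~\cite{KOS04}. Section~\ref{sec:ff} combines the path weights
of~\cite{BT09} with the truncated random light-cones of~\cite{CRS26}. It replaces
the growth of the support, used in~\cite{AG19}, by the growth of entropy, in the
spirit of~\cite{LMRRW24}.

\paragraph{Guiding states.}
Bravyi~\cite{Bra15} showed that the stoquastic problem is in MA if yes-instances
are promised to have an efficiently computable guiding state that is pointwise
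correlated with a groundstate. We make no such promise. Our smooth state may be
almost orthogonal to the groundspace, and its amplitudes are never computed.

\paragraph{Other kinds of witnesses.}
The NLTS Hamiltonians of~\cite{ABN23} come from CSS codes and are thus stoquastic.
So Theorem~\ref{thm:main} cannot be proved by sending a constant-depth quantum
circuit that prepares a low-energy state. Also, a classical oracle separates
StoqMA from MA~\cite{HLS26}. The separating instances are sparse matrices with
hidden labels, whereas we use locality throughout.

\paragraph{Smaller gaps and unbounded degree.}
The exponent in the running time of our main verifier grows very quickly with
$1/\eps$. We do not know whether Theorem~\ref{thm:main} holds with the gap of
Theorem~\ref{thm:ff}. Like~\cite{AG19,CRS26}, we assume bounded degree, and we
leave the general case open.

\paragraph{Organization.}
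Section~\ref{sec:prelim} collects standard tools, and Section~\ref{sec:background}
puts stoquastic Hamiltonians in a normal form. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:main}, and Theorem~\ref{thm:ff} in Section~\ref{sec:ff}.

\section{Preliminaries and Notations}\label{sec:prelim}

All complexity classes are classes of promise problems, and reductions are
deterministic polynomial-time many-one reductions. Logarithms are natural unless
marked otherwise. We write $|x|$ for Hamming weight, $\|\cdot\|$ for the Euclidean
or operator norm, and $E_0(H)$ for the smallest eigenvalue of $H$.

\subsection{Entropy}

We write $\Ent$ for Shannon entropy and $\mathrm{KL}$ for relative entropy. Inside
these, a random variable stands for its distribution. For a distribution $p$, let
$\ket{\sqrt p}=\sum_x\sqrt{p(x)}\ket x$. We use the standard bounds
\begin{equation}\label{eq:hellinger}
 \|\sqrt p-\sqrt{p'}\|^2\le\|p-p'\|_1,\qquad
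 \|\sqrt p-\sqrt{p'}\|^2\le\KL{p}{p'},
\end{equation}
and the Gibbs variational formula
\begin{equation}\label{eq:gibbs}
 \log\E_{p}\,e^{\phi}=\max_\mu\big\{\E_\mu\phi-\KL{\mu}{p}\big\},
\end{equation}
in which the maximum is attained at $\mu\propto p\,e^{\phi}$. A bit with mean
$s$ has entropy
\begin{equation}\label{eq:bit}
 s\log\tfrac1s+(1-s)\log\tfrac1{1-s}\ \ge\ s\log\tfrac1s+s-s^2 .
\end{equation}

\subsection{Polynomial threshold functions}

A \emph{polynomial threshold function} (PTF) of degree $D$ is a function
$\mathrm{sign}(P):\{\pm1\}^N\to\{\pm1\}$, where $P$ is a real polynomial of degree
at most $D$. After a small shift of $P$, we may assume that it has no zero on the
cube. Hence a product of $s$ such functions is a PTF of degree $sD$.

\begin{theorem}[Meka and Zuckerman, Theorem 1.2 of~\cite{MZ13}]\label{thm:mz}
For $0<\zeta<1$ there is a polynomial-time computable generator with seed length
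$2^{O(D)}\log N/\zeta^{8D+3}$ and output in $\{\pm1\}^N$ such that the mean of
every PTF of degree $D$ on its output is within $\zeta$ of the mean on a uniform
string.
\end{theorem}

\section{Background: stoquastic Hamiltonians}\label{sec:background}

\subsection{The problem}

\begin{definition}[Stoquastic $(k,d,q)$-Local Hamiltonian problem]
The input consists of rationals $0\le\alpha<\beta\le1$ and terms $H_1,\dots,H_m$
on $n$ qudits of dimension $q\ge2$. Each term is given as a symmetric rational
matrix on a non-empty set of at most $k$ qudits. It has non-positive off-diagonal
entries and satisfies $0\le H_a\le I$. Each qudit lies in at least one and at most
$d$ of these sets. Let $H=\frac1m\sum_aH_a$.\\
\textbf{Yes.} $E_0(H)\le\alpha$.\\
\textbf{No.} $E_0(H)\ge\beta$.
\end{definition}

Replacing amplitudes by their absolute values cannot raise the energy of a state
under a stoquastic Hamiltonian. So there is always a non-negative groundstate.

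\subsection{A normal form}

\begin{definition}[Normal form]\label{def:normal}
An operator $G$ on $n$ qubits is in \emph{$(k,\Delta,\delta)$-normal form} if
\[
 (G\phi)(x)=\sum_{i=1}^M\Big(V_i(x)\,\phi(x)-J_i(x)\,\phi(x\oplus\tau_i)\Big),
\]
where each \emph{move} $i$ comes with a set $S_i$ of at most $k$ bits, and:
\begin{enumerate}
\item $\tau_i\in\{0,1\}^n$ is non-zero and supported in $S_i$, and $V_i,J_i$
depend only on the bits in $S_i$;
\item $|V_i|\le1$, $\ \delta\le J_i\le1$ and $J_i(x\oplus\tau_i)=J_i(x)$;
\item the sets $S_i$ cover $[n]$, and each of them meets $S_j$ for at most
$\Delta$ indices $j$.
\end{enumerate}
\end{definition}

Note that $n\le kM$. We write $j\sim i$ if $S_j$ meets $S_i$, which includes
$j=i$. We also set $V=\sum_iV_i$, $\ \tau(b)=\bigoplus_{i:b_i=1}\tau_i$ for
$b\in\{0,1\}^M$, and $\partial_iF(x)=F(x\oplus\tau_i)-F(x)$.

\begin{lemma}[Reduction to normal form]\label{lem:normal}
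Let $k'=k\lceil\log_2q\rceil$ and $\Delta=2^{k'}kd$, and fix a rational
$0<\delta<1$. From an instance $H$ one can compute in polynomial time an operator
$G$ in $(k',\Delta,\delta)$-normal form with $M\le2^{k'}m$ and
$|E_0(G)-mE_0(H)|\le\delta M$.
\end{lemma}

\begin{proof}
Encode each qudit in $\lceil\log_2q\rceil$ qubits. Extend each term by the
identity on the strings in which one of its qudits holds an unused pattern. Unused
patterns are then conserved. In a sector containing some, the terms touching them
have been replaced by $I\ge H_a$. So the groundenergy is unchanged.

Create a move for every term $a$ and every non-zero $\tau$ supported on its
qubits, with $S_i$ the set of those qubits and
$J_i(x)=-\bra{x\oplus\tau}H_a\ket x\in[0,1]$. Let $V_i$ be the diagonal of $H_a$
for one move of $a$, and zero for its other moves. This represents $mH$ exactly.
Finally replace $J_i$ by $\max(J_i,\delta)$, which changes the operator by at most
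$\delta M$ in norm.
\end{proof}

\section{Gapped stoquastic Hamiltonians are in NP}\label{sec:main}

In this section $G$ is in $(k,\Delta,\delta)$-normal form, and $O(\cdot)$ hides
constants that depend only on $k,\Delta$ and $\delta$. We begin by defining the
witness.

\begin{definition}[Strategy and cost]\label{def:strategy}
The parameters are positive integers $B,1/h,T,\ell,D$, where $B$ and $1/h$ are
powers of two, $hB\le\frac12$, and $\gamma:=2^{-\ell}/h\le1/B$. The \emph{grid} is
the set of multiples of $\gamma$ in $[1/B,B]$. For $0\le t<T$ and $i\in[M]$, the
\emph{coin} $u_{t,i}$ is a uniform element of $\{0,\dots,2^\ell-1\}$, encoded by
$\ell$ variables in $\{\pm1\}$. The coins are independent.

A \emph{strategy} consists of a string $x_0$ and rational polynomials $P_{t,i}$ of
degree at most $D$, where $P_{t,i}$ involves only the coins of rounds before $t$.
It defines a walk with $X_0=x_0$, whose round $t$ is as follows.
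\begin{enumerate}
\item The \emph{rate} $r_{t,i}$ is the largest grid point not exceeding
$P_{t,i}(u)$, or $1/B$ if there is none.
\item Move $i$ \emph{fires}, written $b_{t,i}=1$, if $u_{t,i}<2^\ell h\,r_{t,i}$.
\item $X_{t+1}=X_t\oplus\tau(b_t)$.
\end{enumerate}
Given the past, the moves thus fire independently with probabilities $hr_{t,i}$.
The \emph{cost} of the strategy is
\[
 \cost=\frac1{TM}\sum_{t,i}\E\,C_i(X_t,r_{t,i}),
 \qquad\text{where}\quad C_i(x,r)=V_i(x)-r+r\log\frac r{J_i(x)} .
\]
\end{definition}

The theorem follows from two lemmas. The first says that the least cost
approximates the groundenergy, and the second that costs can be computed.

\begin{lemma}[Strategies capture the groundenergy]\label{lem:key}
There is a choice of $B,h,T,\ell,D$, depending only on $k,\Delta,\delta$, such
that for every $G$:
\begin{enumerate}
\item every strategy has cost at least $E_0(G)/M-2\delta$;
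\item some strategy of bit length $\mathrm{poly}(M)$ has cost at most
$E_0(G)/M+5\delta$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Estimating the cost]\label{lem:estimate}
For fixed parameters, the cost of a given strategy can be computed to within
$\delta$ in deterministic polynomial time.
\end{lemma}

\begin{mainagain}
\mainbody
\end{mainagain}

\begin{proof}
Apply Lemma~\ref{lem:normal} with a rational $\delta\le2^{-k'}\eps/12$. The
witness is a strategy for $G$ with the parameters of Lemma~\ref{lem:key}. The
verifier checks that it has the required form and estimates its cost by
Lemma~\ref{lem:estimate}. It accepts if the estimate is at most
$m\alpha/M+7\delta$.

For a yes-instance, $E_0(G)/M\le m\alpha/M+\delta$, so some strategy is accepted.
For a no-instance, $E_0(G)/M\ge m\beta/M-\delta$. Every estimate is then at least
$m\beta/M-4\delta\ge m\alpha/M+8\delta$.
\end{proof}

Section~\ref{sec:estimate} proves Lemma~\ref{lem:estimate}, and
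Section~\ref{sec:sound} bounds the cost of any strategy from below.
Section~\ref{sec:smooth} constructs the smooth state, Section~\ref{sec:round}
analyzes one round of its walk, and Section~\ref{sec:degree} approximates its
rates by polynomials. Section~\ref{sec:finish} deduces Lemma~\ref{lem:key}.

\subsection{Estimating the cost}\label{sec:estimate}

\begin{proof}[Proof of Lemma~\ref{lem:estimate}]
A rate $r_{t,i}$ is determined by comparing $P_{t,i}$ with each grid point. The
bit $b_{t,i}$ is determined by this rate and the $\ell$ variables of $u_{t,i}$.
The restriction of $X_t$ to $S_i$ is determined by $x_0$ and the bits $b_{t',j}$
with $t'<t$ and $j\sim i$. Hence $C_i(X_t,r_{t,i})$ is a function of $s$ PTFs of
degree $D$. Both $s$ and the largest absolute value $A$ of this function are
bounded in terms of the parameters.

Its Fourier expansion in these $s$ signs has $2^s$ coefficients of size at most
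$A$, and each monomial is a PTF of degree $sD$. So the generator of
Theorem~\ref{thm:mz}, for degree $sD$ and error $\delta/(2^{s+1}A)$, preserves
every $\E\,C_i(X_t,r_{t,i})$ to within $\delta/2$. It has polynomially many seeds.
We run the walk on each of them and average, computing each $C_i$ to within
$\delta/2$.
\end{proof}

\subsection{Every strategy bounds the groundenergy}\label{sec:sound}

\begin{lemma}[Soundness]\label{lem:sound}
If $B=O(1)$, then every strategy has cost at least $E_0(G)/M-k/(Th)-O(h)$.
\end{lemma}

\begin{proof}
Fix a string $x$, rates $r_i\in[1/B,B]$ and an entrywise positive vector $\phi$.
Let the bits $b_i$ be independent with means $hr_i$. We claim that
\begin{equation}\label{eq:bellman}
 \log(e^{-hG}\phi)(x)\ \ge\ \E\log\phi(x\oplus\tau(b))-h\sum_iC_i(x,r_i)-O(h^2M).
\end{equation}

Expand $e^{-hG}$ in its Dyson series around the diagonal part $V$. All terms are
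entrywise non-negative, so we may keep only those in which no move is repeated.
Let the times $s_i$ be independent and uniform in $[0,h]$. Let $y_s$ be obtained
from $x$ by applying the moves with $b_i=1$ and $s_i<s$. The retained terms give
\[
 (e^{-hG}\phi)(x)\ \ge\sum_{b\in\{0,1\}^M}h^{|b|}\,\phi(x\oplus\tau(b))\;
 \E_{s_1,\dots,s_M}\Big[e^{-\int_0^hV(y_s)\,ds}\prod_{i:b_i=1}J_i(y_{s_i})\Big].
\]
Divide and multiply each summand by the probability of $b$, and apply Jensen's
inequality. The left side of~\eqref{eq:bellman} is then at least
\[
 \E\log\phi(x\oplus\tau(b))-\int_0^h\E V(y_s)\,ds
 +\sum_i\Big(\E\big[b_i\log(hJ_i(y_{s_i}))\big]+\Ent(b_i)\Big).
\]
With probability $1-O(h)$, the string $y_s$ agrees with $x$ on $S_i$. The same
holds for $y_{s_i}$ conditioned on $b_i=1$. Hence $\E V(y_s)=V(x)\pm O(hM)$ and,
since $J_i\ge\delta$,
\[
 \E\big[b_i\log(hJ_i(y_{s_i}))\big]=hr_i\log(hJ_i(x))\pm O(h^2).
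\]
Together with~\eqref{eq:bit}, this proves~\eqref{eq:bellman}.

Let $\phi_t=e^{-(T-t)hG}\mathbf 1$, where $\mathbf 1$ is the all-ones vector. In
round $t$, condition on the earlier coins and apply~\eqref{eq:bellman} to
$\phi_{t+1}$. Summing over $t$ gives
$\log\phi_0(x_0)\ge-ThM\,(\cost+O(h))$. On the other hand,
$\phi_0(x_0)\le2^{n/2}e^{-ThE_0(G)}$ and $n\le kM$. The lemma follows.
\end{proof}

\subsection{A smooth low-energy state}\label{sec:smooth}

For a distribution $p$ on strings, write
\[
 \mathcal E(p)=\bra{\sqrt p}G\ket{\sqrt p}
 =\sum_i\sum_x\Big(V_i(x)p(x)-J_i(x)\sqrt{p(x)p(x\oplus\tau_i)}\Big).
\]
Let $\ket{\sqrt{p_0}}$ be a non-negative groundstate of $G$, and set
$\nu=\delta^2/(32k)$. Let $N(x|z)$ be the probability of obtaining $x$ from $z$
when each bit is flipped independently with probability $\nu$. Define
$p(x)=\sum_zp_0(z)N(x|z)$.

\begin{claim}[Noise costs little energy]\label{cl:noise}
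$\mathcal E(p)\le E_0(G)+\delta M$.
\end{claim}

\begin{proof}
Fix $i$, and let $p'$ be obtained from $p_0$ by applying the noise only outside
$S_i$. This leaves the mean of $V_i$ unchanged. By Cauchy--Schwarz, it does not
decrease $\sum_xJ_i(x)\sqrt{p_0(x)p_0(x\oplus\tau_i)}$. Next,
$\|p-p'\|_1\le2k\nu$, so $\|\sqrt p-\sqrt{p'}\|\le\sqrt{2k\nu}$
by~\eqref{eq:hellinger}. The $i$-th summand of $G$ has norm at most $2$. So
passing from $p'$ to $p$ changes its energy by at most $4\sqrt{2k\nu}=\delta$.
\end{proof}

Set $\kappa=\nu^{-k}$, $\ \Lambda=\log(2\kappa)$ and
\[
 g(s)=\sqrt\kappa\,(s-1)-\sqrt s .
\]
On $[1/(2\kappa),\infty)$, the function $g$ is convex, increasing and
$\sqrt\kappa$-Lipschitz. Its linear part is there to make it increasing, and does
not affect the energy. Indeed, $J_i(x\oplus\tau_i)=J_i(x)$ implies
\begin{equation}\label{eq:g}
 \mathcal E(p)=\E_{x\sim p}\sum_i\Big(V_i(x)
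 +J_i(x)\,g\Big(\frac{p(x\oplus\tau_i)}{p(x)}\Big)\Big),
\end{equation}
and the same holds for any other distribution of full support.

\begin{lemma}[Smooth low-energy state]\label{lem:smooth}
There are constants $\eta,K>0$, depending only on $k,\Delta,\delta$, and a
function $F:\{0,1\}^n\to\mathbb R$ with the following properties. Let $\pi$ be the
distribution proportional to $e^F$, and let
\[
 \rho_i=e^{\partial_iF},\qquad
 \Psi(x)=\sum_i\big(V_i(x)+J_i(x)\,g(\rho_i(x))\big).
\]
\begin{enumerate}
\item[(i)] $|\partial_iF(x)|\le\Lambda$ for all $i$ and $x$.
\item[(ii)] $\sum_i|\partial_iF(x)-\partial_iF(y)|\le K\sqrt{M|x\oplus y|}$ for
all $x$ and $y$.
\item[(iii)] $\E_Q\Psi\le E_0(G)+3\delta M+\KL Q\pi/\eta$ for every distribution
$Q$.
\end{enumerate}
\end{lemma}

Taking $Q=\pi$ shows that $\ket{\sqrt\pi}$ has energy at most $E_0(G)+3\delta M$.
We need general $Q$ because our walk will preserve $\pi$ only approximately.

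\begin{proof}
The constant $\eta<1$ is chosen small enough at two places below. Within this
proof, the constants in $O(\cdot)$ do not depend on it.

\medskip\noindent\emph{The penalized program.}
Let $R_i(x,z)=N(x\oplus\tau_i|z)/N(x|z)$. It lies in $[1/\kappa,\kappa]$ and
depends only on the bits of $x$ and $z$ in $S_i$. Let $\mu$ range over the
distributions on the support of $p_0$. Write $\mu|_i$ for the marginal of $\mu$ on
$S_i$, and $R_i(x,\mu)=\E_{z\sim\mu}R_i(x,z)$. Define
\begin{align*}
 \Phi(x,\mu)&=\sum_i\Big(V_i(x)+J_i(x)\,g(R_i(x,\mu))+\delta\,\|\mu|_i\|^2\Big),\\
 W(x,\mu)&=\E_{z\sim\mu}\log N(x|z)-\KL\mu{p_0}-\eta\,\Phi(x,\mu).
\end{align*}
Let $\mu^0_x(z)=p_0(z)N(x|z)/p(x)$ be the posterior. By~\eqref{eq:gibbs},
\begin{equation}\label{eq:W}
 W(x,\mu)\le\log p(x)-\eta\,\Phi(x,\mu),\qquad\text{with equality at }\mu=\mu_x^0 .
\end{equation}
Since $R_i(x,\mu_x^0)=p(x\oplus\tau_i)/p(x)$ and $\|\mu|_i\|\le1$,
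Equation~\eqref{eq:g} and Claim~\ref{cl:noise} give
\begin{equation}\label{eq:Phi0}
 \E_{x\sim p}\,\Phi(x,\mu_x^0)\le E_0(G)+2\delta M .
\end{equation}

The $j$-th summand of $\Phi$ is $O(1)$ and depends on $x$ only through $S_j$. It
depends on $\mu$ only through $\mu|_j$, in an $O(1)$-Lipschitz way. Therefore
changing one bit of $x$ changes $W$ by $O(1)$, and
\begin{equation}\label{eq:A}
 A_i(x,\mu):=W(x\oplus\tau_i,\mu)-W(x,\mu)=\E_{z\sim\mu}\log R_i(x,z)\pm O(\eta).
\end{equation}
We take $\eta$ small enough that $|A_i|\le\Lambda$. By the same locality,
\begin{equation}\label{eq:Alip}
 |A_i(x,\mu)-A_i(y,\mu')|\le O(1)\sum_{j\sim i}
 \Big(|(x\oplus y)_{S_j}|+\|\mu|_j-\mu'|_j\|\Big).
\end{equation}

\medskip\noindent\emph{Definition of $F$.}
We will control derivatives of the optimum, while (ii) concerns finite
differences. To pass between the two, we allow fractional moves. For
$\xi\in[0,1]^M$, let $b$ have independent bits with means $\xi_i$, and put
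\[
 W_\xi(x,\mu)=\E_b\,W(x\oplus\tau(b),\mu),\qquad
 f(x,\xi)=\max_\mu W_\xi(x,\mu).
\]
The objective is continuous, and strictly concave in $\mu$. So the maximizer
$\mu_{x,\xi}$ is unique and continuous in $\xi$. Now let $\sigma=\eta^2$ and draw
the $\xi_i$ independently: $\xi_i$ is uniform in $[0,1]$ with probability
$\sigma$, and $0$ otherwise. Define
\[
 F(x)=\E_\xi\,f(x,\xi).
\]
Property (i) is immediate from $|A_i|\le\Lambda$.

\medskip\noindent\emph{Strong concavity.}
We claim that for $\mu^*=\mu_{x,\xi}$ and every $\mu$,
\begin{equation}\label{eq:concave}
 W_\xi(x,\mu)\le f(x,\xi)-\KL\mu{\mu^*}-\eta\delta\sum_j\|\mu|_j-\mu^*|_j\|^2 .
\end{equation}
Let $\mu_s=(1-s)\mu^*+s\mu$ for $0<s<1$. We have
\[
 (1-s)\KL{\mu^*}{p_0}+s\KL\mu{p_0}-\KL{\mu_s}{p_0}
 =(1-s)\KL{\mu^*}{\mu_s}+s\KL\mu{\mu_s}.
\]
Apart from the relative entropy and the squared norms, all terms of $W_\xi$ are
concave in $\mu$, because $g$ is convex and $J_i\ge0$. Hence
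\begin{align*}
 f(x,\xi)\ge W_\xi(x,\mu_s)\ge{}&(1-s)f(x,\xi)+sW_\xi(x,\mu)+s\KL\mu{\mu_s}\\
 &+s(1-s)\,\eta\delta\sum_j\|\mu|_j-\mu^*|_j\|^2 .
\end{align*}
Rearrange, divide by $s$ and let $s\to0$. Lower semicontinuity of relative entropy
gives~\eqref{eq:concave}.

\medskip\noindent\emph{Proof of (ii).}
The functions $W_\xi(x,\cdot)$ and $W_\xi(y,\cdot)$ differ everywhere by
$O(|x\oplus y|)$. So $\mu_{y,\xi}$ is within $O(|x\oplus y|)$ of being optimal for
$x$. By~\eqref{eq:concave} and Cauchy--Schwarz,
\begin{equation}\label{eq:stable}
 \sum_j\big\|\mu_{x,\xi}|_j-\mu_{y,\xi}|_j\big\|
 \le O\big(\sqrt{M|x\oplus y|/\eta}\big).
\end{equation}

As a function of $\xi_i$, the quantity $W_\xi(x,\mu)$ is affine. Its slope
$A_{i,\xi}(x,\mu)$ is the mean of $A_i(x\oplus\tau(b),\mu)$ with $b_i$ set to $0$.
As an average over common shifts of $x$ and $y$, it also
satisfies~\eqref{eq:Alip}. The maximum $f$ is thus convex and Lipschitz in
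$\xi_i$. The slope $A_{i,\xi}(x,\mu_{x,\xi})$ is a subgradient of $f$, and hence
its derivative almost everywhere.

Replacing $x$ by $x\oplus\tau_i$ has the same effect on $f$ as replacing $\xi_i$
by $1-\xi_i$. This preserves the uniform distribution on $[0,1]$, so only the atom
at $0$ contributes to $\partial_iF$:
\[
 \partial_iF(x)=(1-\sigma)\,\E_\xi\big[f(x,\xi)|_{\xi_i=1}-f(x,\xi)|_{\xi_i=0}\big]
 =\frac{1-\sigma}\sigma\,
 \E_\xi\big[\mathbf 1_{\xi_i>0}\,A_{i,\xi}(x,\mu_{x,\xi})\big].
\]
The second equality is the fundamental theorem of calculus in $\xi_i$. In the last
expression the distribution of $\xi$ is the same for all $i$. We may therefore
subtract the expressions for $x$ and $y$, and sum over $i$ inside the expectation.
Using~\eqref{eq:Alip}, \eqref{eq:stable} and $|x\oplus y|\le kM$, we get (ii) with
$K=O(\sigma^{-1}\eta^{-1/2})$.

\medskip\noindent\emph{Proof of (iii).}
The string $x\oplus\tau(b)$ differs from $x$ on $S_i$ with probability at most
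$\sum_{j\sim i}\xi_j$. So~\eqref{eq:A}, \eqref{eq:concave} and~\eqref{eq:gibbs}
give, for every $\mu$,
\begin{align*}
 W_\xi(x\oplus\tau_i,\mu)
 &\le f(x,\xi)-\KL\mu{\mu_{x,\xi}}+\E_{z\sim\mu}\log R_i(x,z)
   +O\Big(\eta+\sum_{j\sim i}\xi_j\Big)\\
 &\le f(x,\xi)+\log R_i(x,\mu_{x,\xi})+O\Big(\eta+\sum_{j\sim i}\xi_j\Big).
\end{align*}
Maximize over $\mu$, average over $\xi$ and use the concavity of the logarithm.
This yields $\rho_i(x)\le\E_\xi R_i(x,\mu_{x,\xi})+O(\eta)$. Since $g$ is
increasing, Lipschitz and convex, it follows that
\begin{equation}\label{eq:PsiPhi}
 \Psi(x)\le\E_\xi\,\Phi(x,\mu_{x,\xi})+O(\eta M).
\end{equation}

Next, $|W_\xi(x,\mu)-W(x,\mu)|\le\Lambda\sum_i\xi_i$, and this bound has mean
$O(\eta^2M)$. Apply~\eqref{eq:W} at $\mu_x^0$ for a lower bound on $F$, and at
$\mu_{x,\xi}$, together with~\eqref{eq:PsiPhi}, for an upper bound:
\[
 -\eta\,\Phi(x,\mu_x^0)-O(\eta^2M)\ \le\ F(x)-\log p(x)\ \le\
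 -\eta\,\Psi(x)+O(\eta^2M).
\]
By the lower bound, Jensen's inequality and~\eqref{eq:Phi0},
\[
 \log\sum_xe^{F(x)}\ge-\eta\,\big(E_0(G)+2\delta M\big)-O(\eta^2M).
\]
With the upper bound, we conclude that for every $x$,
\[
 \log\frac{p(x)}{\pi(x)}\ge\eta\,\big(\Psi(x)-E_0(G)-2\delta M-O(\eta M)\big).
\]
Take $\eta$ small enough that the term $O(\eta M)$ is at most $\delta M$. Then
(iii) follows from $\KL Q\pi=\KL Qp+\E_Q\log(p/\pi)\ge\E_Q\log(p/\pi)$.
\end{proof}

From now on $F,\pi,\rho_i$ and $\Psi$ are those of Lemma~\ref{lem:smooth}, and
$K$ and $1/\eta$ are absorbed into $O(\cdot)$. We fix $B$ to be the least power of
two with $B\ge2\kappa/\delta$. Then $J_i\rho_i^\theta\in[1/B,B]$ for all
$\theta\in[0,1]$.

\subsection{One round of the walk}\label{sec:round}

Call a family of functions $(\phi_i)_{i\in[M]}$ \emph{smooth} if $|\phi_i|=O(1)$
and, for all $x$ and $y$,
\[
 \sum_i|\phi_i(x)-\phi_i(y)|=O\big(\sqrt{M|x\oplus y|}\big).
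\]
The family $(\partial_iF)$ is smooth by Lemma~\ref{lem:smooth}, and $(J_i)$ is
smooth by locality. So is any fixed Lipschitz function of the pair
$(J_i,\partial_iF)\in[\delta,1]\times[-\Lambda,\Lambda]$.

In continuous time, the rates $J_i\sqrt{\rho_i}$ preserve $\pi$. The case
$\theta=\frac12$ of the next lemma says that a parallel round with approximately
these rates nearly does so. The case $\theta=0$ will let us remove the linear part
of $g$.

\begin{lemma}[One round]\label{lem:round}
Let $0<h\le1/(2B)$ and $\theta\in\{0,\frac12\}$, and put $c_i=J_i\rho_i^\theta$
and $c_i'=J_i\rho_i^{1-\theta}$. Let a string $X$ and rates $r\in[1/B,B]^M$ be
jointly distributed, with
\begin{equation}\label{eq:close}
 \sum_i\E\,|r_i-c_i(X)|\le\sqrt h\,M .
\end{equation}
Given $(X,r)$, let the bits $b_i$ be independent with means $hr_i$, and let
$Y=X\oplus\tau(b)$. Then
\begin{enumerate}
\item[(a)] $\E[F(Y)-F(X)]=h\sum_i\E[c_i(X)\,\partial_iF(X)]\pm O(h^{3/2}M)$;
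\item[(b)] $\KL Y\pi\le\KL X\pi+h\sum_i\E[c_i'(X)-c_i(X)]+O(h^{3/2}M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\le h$, define $Y_s$ like $Y$ but with means $sr_i$. Let $Y_s^{-i}$ be the
same string with $b_i$ reset to $0$. Given $(X,r)$, we have $Y_s^{-i}=Y_s$ with
probability $1-O(h)$, and the mean of $|Y_s\oplus X|$ is $O(hM)$. By Jensen's
inequality, every smooth family satisfies
\begin{equation}\label{eq:freeze}
 \sum_i\E\,|\phi_i(Y_s)-\phi_i(X)|+\sum_i\E\,|\phi_i(Y_s^{-i})-\phi_i(X)|
 =O(\sqrt h\,M).
\end{equation}

For (a), the conditional mean of $F(Y_s)$ is multilinear in the firing
probabilities. Hence
\[
 \frac d{ds}\E F(Y_s)=\sum_i\E\big[r_i\,\partial_iF(Y_s^{-i})\big]
 =\sum_i\E\big[c_i(X)\,\partial_iF(X)\big]\pm O(\sqrt h\,M)
\]
by~\eqref{eq:freeze} and~\eqref{eq:close}. Now integrate over $s\in[0,h]$.

For (b), the pairs $(X,b)$ and $(Y,b)$ determine each other, so
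\[
 \Ent(Y)-\Ent(X)=\Ent(b\,|\,X)-\Ent(b\,|\,Y).
\]
Conditioning also on $r$ and using~\eqref{eq:bit}, we have
\[
 \Ent(b\,|\,X)\ge h\sum_i\E\Big[r_i\log\frac1{hr_i}+r_i\Big]-O(h^2M).
\]
The entropy of $b$ given $Y$ is at most its cross-entropy with independent bits of
means $hc_i'(Y)$. When $b_i=1$ we have $Y=Y_h^{-i}\oplus\tau_i$. Also, $b_i$ is
independent of $Y_h^{-i}$ given $(X,r)$. Therefore
\begin{align*}
 \Ent(b\,|\,Y)
 &\le h\sum_i\E\Big[r_i\log\frac1{h\,c_i'(Y_h^{-i}\oplus\tau_i)}+c_i'(Y)\Big]
   +O(h^2M)\\
 &\le h\sum_i\E\Big[r_i\log\frac{\rho_i(X)}{h\,c_i(X)}+c_i'(X)\Big]+O(h^{3/2}M).
\end{align*}
The second line uses the identity $c_i'(x\oplus\tau_i)=c_i(x)/\rho_i(x)$,
and~\eqref{eq:freeze} for the families $\log(\rho_i/c_i)$ and $c_i'$.

Subtract the two bounds. The terms with $\log h$ cancel exactly. What remains is
Lipschitz in $r_i$, so by~\eqref{eq:close} we may replace $r_i$ by $c_i(X)$:
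\[
 \Ent(Y)-\Ent(X)\ge
 h\sum_i\E\big[c_i(X)-c_i'(X)-c_i(X)\,\partial_iF(X)\big]-O(h^{3/2}M).
\]
Add (a), and note that
$\KL X\pi-\KL Y\pi=\Ent(Y)-\Ent(X)+\E[F(Y)-F(X)]$.
\end{proof}

Define the \emph{local energy} of $\ket{\sqrt\pi}$ at $x$ by
$L(x)=\sum_i\big(V_i(x)-J_i(x)\sqrt{\rho_i(x)}\big)$.

\begin{corollary}[Low local energy near $\pi$]\label{cor:local}
For every distribution $Q$ and every $0<s\le1/(2B)$,
\[
 \E_QL\le E_0(G)+3\delta M+O\big(\KL Q\pi/s+\sqrt s\,M\big).
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:round}(b) with step size $s$, $\theta=0$, $X\sim Q$ and
$r_i=J_i(X)$. Its left side is non-negative, so
\[
 -\sum_i\E_Q\big[J_i(\rho_i-1)\big]\le\KL Q\pi/s+O(\sqrt s\,M).
\]
Since $L=\Psi-\sqrt\kappa\sum_iJ_i(\rho_i-1)$, the statement follows from
Lemma~\ref{lem:smooth}(iii).
\end{proof}

\subsection{Low-degree rates}\label{sec:degree}

In the rest of this section, $c_i=J_i\sqrt{\rho_i}$.

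\begin{lemma}[Polynomials can follow the smooth walk]\label{lem:degree}
Given $h$ and $T$, there are $\ell$ and $D$, depending only on $h,T,k,\Delta$ and
$\delta$, with the following property. For every string $x_0$ there is a strategy
of bit length $\mathrm{poly}(M)$ that starts at $x_0$ and satisfies
\[
 e_t:=\frac1M\sum_i\E\,|r_{t,i}-c_i(X_t)|\le\sqrt h\qquad\text{for all }t<T.
\]
\end{lemma}

\begin{proof}
Recall that $\gamma=2^{-\ell}/h$, and set $D=\ell/\gamma$. We choose $\ell$ at the
end. The polynomials are defined round by round. Once those of the rounds before
$t$ are fixed, $\phi_{t,i}=c_i(X_t)$ is a function of the coins of those rounds.
Let $P_{t,i}$ be the part of degree at most $D$ of its Fourier expansion, with the
coefficients rounded so that no value changes by more than $\gamma$. There are
polynomially many coefficients, each of size at most $B$, so the description has
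polynomial length.

Let $u'$ be obtained from $u$ by flipping each variable independently with
probability $1/D$. Primes denote the walk on $u'$. Put
\[
 d_t=\frac1M\,\E\,|X_t\oplus X_t'|\le k,\qquad
 a_t=\frac1M\sum_i\E\,(\phi_{t,i}-\phi_{t,i}')^2 .
\]
Since $(c_i)$ is smooth, $a_t=O(\sqrt{d_t})$. For any function $\phi$ on the cube,
\[
 \E\,(\phi(u)-\phi(u'))^2=2\sum_S\big(1-(1-2/D)^{|S|}\big)\widehat\phi(S)^2
 \ \ge\sum_{|S|>D}\widehat\phi(S)^2 .
\]
So truncation to degree $D$ causes an average error of at most $\sqrt{a_t}$.
Rounding the coefficients adds at most $\gamma$. So does rounding to the grid,
because $\phi_{t,i}\in[1/B,B]$. Thus
\begin{equation}\label{eq:et}
 e_t\le\sqrt{a_t}+2\gamma=O\big(d_t^{1/4}+\gamma\big).
\end{equation}

The coins $u_{t,i}$ and $u'_{t,i}$ differ with probability at most
$\ell/D=\gamma$. If they agree, their common value is uniform and independent of
the two rates. Hence
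\[
 \Pr[b_{t,i}\ne b'_{t,i}]\le\gamma+h\,\E\,|r_{t,i}-r'_{t,i}|.
\]
By the triangle inequality, the average over $i$ of $\E\,|r_{t,i}-r'_{t,i}|$ is at
most $2e_t+\sqrt{a_t}$. A move flips at most $k$ bits, and so
\begin{equation}\label{eq:dt}
 d_{t+1}\le d_t+k\big(\gamma+2e_t+\sqrt{a_t}\big)=O\big(d_t^{1/4}+\gamma\big).
\end{equation}

We have $d_0=0$, and the constants in~\eqref{eq:et} and~\eqref{eq:dt} do not
depend on $\ell$, $M$ or $x_0$. Iterating $T$ times bounds $\max_{t<T}e_t$ by a
quantity that tends to $0$ with $\gamma$, uniformly in $G$ and $x_0$. Choose
$\ell$ so large that this quantity is at most $\sqrt h$ and $\gamma\le1/B$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:key}}\label{sec:finish}

\begin{proof}
The constant $B$ has already been fixed. Let
$\Theta=\lceil\max(k,\Lambda)/\delta\rceil$ and $T=\Theta/h$, so that $Th=O(1)$.
We take $h$ sufficiently small, and then $\ell$ and $D$ from
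Lemma~\ref{lem:degree}. The first statement follows from Lemma~\ref{lem:sound}.

For the second, draw $x_0$ from $\pi$ and run the strategy that
Lemma~\ref{lem:degree} provides for $x_0$. It suffices to bound the cost on
average over $x_0$, so all distributions below include this choice.

Every round satisfies~\eqref{eq:close} with $\theta=\frac12$, and in that case
$c_i'=c_i$. Since $X_0\sim\pi$, Lemma~\ref{lem:round}(b) gives
\[
 \KL{X_t}\pi=O(Th^{3/2}M)=O(\sqrt h\,M)\qquad\text{for all }t\le T.
\]
Corollary~\ref{cor:local} with $s=h^{1/3}$ then gives
\begin{equation}\label{eq:Lt}
 \E\,L(X_t)\le E_0(G)+3\delta M+O(h^{1/6}M).
\end{equation}

By definition,
$\sum_iC_i(x,c_i(x))=L(x)+\frac12\sum_ic_i(x)\,\partial_iF(x)$. Also, $C_i$ is
$O(1)$-Lipschitz in the rate. So Lemmas~\ref{lem:degree} and~\ref{lem:round}(a)
imply
\[
 \sum_i\E\,C_i(X_t,r_{t,i})\le
 \E\,L(X_t)+\frac1{2h}\,\E\big[F(X_{t+1})-F(X_t)\big]+O(\sqrt h\,M).
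\]
The middle term telescopes over $t$. The strings $X_T$ and $X_0$ differ by
$\tau(b)$ for some $b\in\{0,1\}^M$, so $F(X_T)-F(X_0)\le\Lambda M$.
With~\eqref{eq:Lt}, the average cost is at most
\[
 \frac{E_0(G)}M+3\delta+\frac\Lambda{2\Theta}+O(h^{1/6}),
\]
which is at most $E_0(G)/M+5\delta$ for small enough $h$.
\end{proof}

\section{Sub-constant gap without uniformity}\label{sec:ff}

We now prove Theorem~\ref{thm:ff}. For non-uniform terms, frustration can come
from inconsistent amplitude ratios. The verifier of~\cite{BT09} detects this
through the weight of a long path, and the non-local nature of that test is the
obstacle identified in~\cite{AG19}. We use the fact that the \emph{expected
logarithm} of the weight is a sum over steps, each of which can be computed inside
a light-cone.

Let $\Pi_a$ be the projector onto the kernel of $H_a$. It is rational and can be
computed exactly. By Proposition~4.1 of~\cite{BT09}, the groundspace projector of
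a stoquastic matrix is a sum of projectors onto non-negative unit vectors with
disjoint supports. So $\Pi_a$ is such a sum, possibly empty. We call the supports
\emph{blocks}, and regard them as sets of $n$-symbol strings.

Let $w_a(x)=\bra x\Pi_a\ket x$, and call $x$ \emph{$a$-bad} if $w_a(x)=0$. The
other strings are exactly those in the blocks, and $w_a$ sums to $1$ on each
block. An \emph{$a$-step} from a string $x$ that is not $a$-bad moves to a string
$y$ of the same block with probability $w_a(y)$. Its \emph{gain} is
$\log(w_a(y)/w_a(x))$. The step reads and changes only the qudits of $H_a$.

\begin{lemma}[Energy yields entropy or gain]\label{lem:gain}
Let $Q$ be a distribution with no $a$-bad string in its support, and let $Q'$ be
the distribution after an $a$-step. Then
\[
 \Ent(Q')-\Ent(Q)+\E[\mathrm{gain}]\ \ge\ \bra{\sqrt Q}H_a\ket{\sqrt Q}.
\]
\end{lemma}

\begin{proof}
On each block, $Q'$ equals $w_a$ times the $Q$-probability of the block.
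Substituting this shows that the left side equals $\KL Q{Q'}$, which is at least
$\|\sqrt Q-\sqrt{Q'}\|^2$ by~\eqref{eq:hellinger}. The vector $\sqrt{Q'}$ lies in
the range of $\Pi_a$. So this squared distance is at least
$\bra{\sqrt Q}(I-\Pi_a)\ket{\sqrt Q}$. Finally, $I-\Pi_a\ge H_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ff}]
\emph{The walk.} We truncate a random sequence of terms as in~\cite{CRS26}. Let
$T=\lceil(2nq+4)/\beta\rceil$, and choose $a_1,\dots,a_T\in[m]$ independently and
uniformly. The \emph{cone} of time $t$ is found by scanning $t,t-1,\dots,1$. We
keep $t$, and every index whose term overlaps the term of an index already kept.

If $s$ indices have been kept, the next one is kept with probability at most
$skd/m$. So the expected size of a cone is at most $(1+kd/m)^T\le e^{kdT/m}$. Let
\[
 Z=\big\lceil 2\cdot3^{\lceil kdT/m\rceil}/\beta\big\rceil .
\]
Since $n\le km$, we have $Z=e^{O(1/\beta)}$, where constants now depend on
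$k,d,q$. Starting from a string $x_0$, the walk performs the $a_t$-step if the
cone of $t$ has size at most $Z$, and skips it otherwise. By Markov's inequality,
each step is skipped with probability at most $\beta/2$.

The cone of any index in a cone is contained in that cone. So if step $t$ is
performed, all the steps of its cone are performed too. Steps outside the cone do
not touch the qudits of later steps inside it. Hence the behavior of step $t$ can
be found by running only the steps of its cone from $x_0$.

\medskip\noindent\emph{The verifier.} The witness is $x_0$. The verifier lists the
sequences of at most $Z$ terms in which each term but the last overlaps a later
one. There are at most $mZ(kdZ)^Z$ of them. For each one, it follows the at most
$q^{kZ}$ trajectories from $x_0$, and rejects if an $a$-step is ever attempted
from an $a$-bad string.

Otherwise the walk is well defined. Let $\Gamma$ be its expected total gain. It is
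a sum over times $t$ and listed sequences. Each summand is the probability that
the sequence is the cone of $t$, times the expected gain of its last step. The
second factor is obtained from the trajectories. The first is obtained by dynamic
programming along the backward scan: a scanned term is the next prescribed one
with probability $1/m$, and it is passed over with probability equal to the
fraction of terms disjoint from all those kept.

The verifier computes $\Gamma$ to within $\frac12$, and accepts if the result is
at most $1$. This takes time polynomial in the input length, multiplied by
$\exp(e^{O(1/\beta)})$. The last factor is polynomial in $n$ if
$\beta\ge C/\log\log n$ and $C$ is large enough.

\medskip\noindent\emph{Completeness.} Let $\psi$ be a non-negative state of energy
zero, and let $x_0$ maximize $\psi$. Since $\Pi_a\psi=\psi$, the vector $\psi$
vanishes on $a$-bad strings, and $\psi^2$ is proportional to $w_a$ on each block.
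So every trajectory stays in the support of $\psi$ and meets no bad string. If it
ends at $y$, its total gain is $\log(\psi(y)^2/\psi(x_0)^2)\le0$. Thus
$\Gamma\le0$, and the verifier accepts.

\medskip\noindent\emph{Soundness.} Suppose that $E_0(H)\ge\beta$ and that no bad
string was found. Let $Q_t$ be the distribution of the string after time $t$,
given $a_1,\dots,a_t$. The term $a_t$ is uniform and independent of $Q_{t-1}$. So
its energy in $\ket{\sqrt{Q_{t-1}}}$ has mean at least $\beta$, and skipped steps
account for at most $\beta/2$ of this mean. By Lemma~\ref{lem:gain},
\[
 \E\big[\Ent(Q_t)-\Ent(Q_{t-1})\big]+\E[\text{gain at time }t]\ge\beta/2 .
\]
Summing over $t$ gives $\Gamma\ge\beta T/2-n\log q\ge2$, and the verifier rejects.
\end{proof}

\end{document}
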